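\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{them}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\dif{\partial}
\def\ep{\varepsilon}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\def\cD{{\mathcal D}}

\begin{document}

\title{Cauchy problem for operators with effectively hyperbolic characteristics of arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At double characteristics, effective hyperbolicity makes the Cauchy problem $C^\infty$ well-posed for all lower order terms. At higher multiplicity these terms must satisfy the Ivrii--Petkov condition. We extend effective hyperbolicity to every multiplicity and prove that a uniform Ivrii--Petkov condition then gives $C^\infty$ well-posedness. For scalar operators with analytic coefficients this condition is also necessary. No factorization, no smoothness of the multiple set and no time function is assumed. As a consequence, uniformly diagonalizable systems with effectively hyperbolic determinant are strongly hyperbolic.
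\end{abstract}

\smallskip
{\footnotesize Keywords: Cauchy problem, effective hyperbolicity, Ivrii--Petkov condition, generalized bicharacteristic, FBI transform.}

\smallskip
{\footnotesize Mathematics Subject Classification: Primary 35L30, Secondary 35L45, 35A27}

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq:CP}
Pu=\sum_{j=0}^mP_{m-j}(t,x,D_t,D_x)u=f,\qquad u=0\ \text{ for }t<t_0,
\end{equation}
near the origin of $\R^{1+d}$. Here $m\ge2$, $D=-i\dif$, the coefficients are $C^\infty$, and $P_{m-j}$ is homogeneous of degree $m-j$. The principal symbol $p=P_m$ is scalar, while the lower order terms may be square matrices. We call \eqref{eq:CP} \emph{$C^\infty$ well-posed} if there is a neighborhood $U$ of the origin such that, for all $t_0$ near $0$ and all $f\in C_0^\infty(U)$ vanishing for $t<t_0$, it has exactly one solution $u\in C^\infty(U)$. Throughout we assume that
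\begin{equation}\label{eq:hyp}
p=\prod_{j=1}^m\big(\tau-\lambda_j(t,x,\xi)\big),\qquad \lambda_1\le\dots\le\lambda_m\ \text{ real},
\end{equation}
for $(t,x)$ in a full neighborhood of the origin.

For scalar $P$, Ivrii and Petkov \cite{IP} showed that well-posedness requires
\begin{equation}\tag{IP}
\text{$P_{m-j}$ vanishes to order $r-2j$ at each characteristic of multiplicity $r>2j$.}
\end{equation}
For $r=2$ this is void. They also showed that well-posedness for all lower order terms forces \emph{effective hyperbolicity}: the Hamilton map has nonzero real eigenvalues at each singular point of $p=0$. The converse is Ivrii's conjecture. It was established for double characteristics in \cite{I,Mel,Iw1,N1}. Nishitani \cite{N5} completed it by treating the triple characteristics which can occur on $t=0$ when $p$ is hyperbolic only for $t\ge0$. This settles when no condition on the lower order terms is needed. For higher multiplicities the corresponding question is when the condition of Ivrii and Petkov is the only one.

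Earlier answers start from a given structure of the multiple set. In \cite{N2} this set is a manifold, the localization of $p$ is strictly hyperbolic across it, and the propagation cone is transversal to it, with a further restriction explained in \cite{N4}. Kajitani, Nishitani and Wakabayashi \cite{KNW} assume instead, roughly speaking, that finitely many smooth time functions control the separation of the roots. Smooth factors which cross normally, with a sign condition on their Poisson brackets, are studied in \cite{Iw2,N3}. Without transversality (IP) can be insufficient \cite{BN}. At a double characteristic, by contrast, the localization alone decides, however irregular the double set is. We give a condition on localizations for every multiplicity.

Write $y=(t,x)$, $\eta=(\tau,\xi)$, $X=(y,\eta)$, and let $\theta$ be the unit vector in the $\tau$ direction. Let $q$ be $p$, or a polynomial in $X$ which is hyperbolic with respect to $\theta$. If $q(Y)=0$, the localization $q_Y$ is the first nonzero term of the Taylor expansion at $Y$. Let $\Gamma(q_Y)$ be the component of $\theta$ in $\{q_Y\ne0\}$, and let $H_\ell=\ell_\eta\cdot\dif_y-\ell_y\cdot\dif_\eta$. The compact convex set
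\[
K_q(Y)=\{H_\ell\mid \ell\text{ a linear form},\ \ell\ge0\text{ on }\Gamma(q_Y),\ \ell(\theta)=1\}
\]
is the section $dt=1$ of the propagation cone. As in \cite{W1}, a \emph{generalized bicharacteristic} of $q$ is a Lipschitz curve $Y(z)$ in $\{q=0\}$ with $\dot Y\in K_q(Y)$ almost everywhere.

\begin{definition}\label{def:eff}\rm
A \emph{limit localization} of $p$ at $\bar X$ is a nonzero homogeneous polynomial which is a locally uniform limit of $c_kp(X_k+s_k\,\cdot\,)$, with $X_k\to\bar X$, $s_k\downarrow0$, $c_k\in\R$. A multiple characteristic $\bar X$ is \emph{effective} if no limit localization $q$ at $\bar X$ has a generalized bicharacteristic $Y(z)$, $0\le z\le1$, such that $Y(0)=0$ and $Y(1)$ is a multiple characteristic of $q$.
\end{definition}

For double characteristics this is effective hyperbolicity. Section \ref{sec:ex} proves this and gives criteria at higher multiplicity.

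Let $\delta_1(X)\le\dots\le\delta_m(X)$ be the numbers $|\tau-\lambda_j|$ in increasing order. We use the following uniform version of (IP), of the kind used in \cite{KNW}:
\begin{equation}\tag{L}
|P_{m-j}(X)|\le C\,\delta_{2j+1}(X)\cdots\delta_m(X),\qquad 2j<m,\ |\eta|=1,\ y\text{ near }0.
\end{equation}
Our results are as follows.

\begin{them}\label{thm:main}
Assume that every multiple characteristic over the origin is effective and that {\rm(L)} holds. Then the Cauchy problem \eqref{eq:CP} is $C^\infty$ well-posed.
\end{them}

Let $\Sigma_r$ be the set of characteristics of multiplicity at least $r$.

\begin{them}\label{thm:iff}
Let $P$ be scalar, and assume that every multiple characteristic over the origin is effective.
\begin{enumerate}
\item[\rm(i)] If the coefficients are real analytic, \eqref{eq:CP} is $C^\infty$ well-posed if and only if {\rm(L)} holds.
\item[\rm(ii)] Suppose that the coefficients are $C^\infty$ and that, for $|\eta|=1$ and $y$ near $0$,
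\begin{equation}\tag{R}
\min\{1,{\rm dist}(X,\Sigma_r)\}\le C\delta_r(X),\qquad 3\le r\le m.
\end{equation}
Then \eqref{eq:CP} is $C^\infty$ well-posed if and only if {\rm(IP)} holds near the origin.
\end{enumerate}
\end{them}

\begin{them}\label{thm:sys}
Let $A(y,\xi)=\sum A_j(y)\xi_j$ have $C^\infty$ coefficients and be uniformly diagonalizable with real eigenvalues. Assume that every multiple characteristic of $\det(\tau-A)$ over the origin is effective. Then the Cauchy problem for $D_t-A(y,D_x)+B(y)$ is $C^\infty$ well-posed for every smooth $B$.
\end{them}

Uniform diagonalizability alone is not sufficient \cite{Me}. Theorem \ref{thm:sys} includes transversally strictly hyperbolic systems with a transversal propagation cone, for which the result was expected in \cite{N4}.

The proofs use effectiveness only through the weaker condition (S) of Section \ref{sec:soj}, so all three theorems hold under (S). We do not prove that either condition is necessary. Also, because of \eqref{eq:hyp}, Theorem \ref{thm:main} contains the double characteristic case of Ivrii's conjecture for operators hyperbolic in a full neighborhood, but not the one-sided theorem of \cite{N5}.

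\section{Outline of the proof of Theorem \ref{thm:main}}

Rescale frequencies of size $1/h$ to size one. Under (L) one expects a wave to be amplified at a rate at most $C/(\delta_2+h^{1/2})$. Using the compactness results of Section \ref{sec:lim}, we show in Section \ref{sec:soj} that an approximate bicharacteristic spends only a time $O(\ep)$ in the set $\delta_2\le\ep$. Summing over dyadic $\ep$, the total amplification should be a power of $1/h$.

In Section \ref{sec:weight} we turn this into a weight $e^{-\Phi/h}$. It takes the place of the explicit weights of \cite{N1,N5}. It is defined by a supremum over curves, like the time functions of Lorentzian geometry \cite{FS}. It depends on $\tau$, so it can follow each sheet of $p=0$ separately.

We apply the weight after an FBI transform, as in \cite{Sj,Ma}, where it acts by multiplication. An integration by parts (Section \ref{sec:est}) then reduces the estimate to a pointwise inequality for $p$ at a complex point. That inequality is proved in Section \ref{sec:mult}, with Leray's multiplier $\dif_\tau p$ and an elliptic correction. Section \ref{sec:proof} deduces existence and uniqueness. The necessity of (L) is proved in Section \ref{sec:nec} by the maximum principle.

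\section{Limit localizations}\label{sec:lim}

All estimates are local in $\{\eta\ne0\}$, and $A\simeq B$ means $A/C\le B\le CA$. Put $\mu_j=\tau-\lambda_j$ and
\[
\pi_k=\delta_{k+1}\cdots\delta_m\quad(\pi_k=1\text{ for }k\ge m),\qquad \pi(X,s)=\prod_{j=1}^m(\delta_j(X)+s).
\]
By Bronshtein's theorem \cite{Br,W2} the $\lambda_j$ are locally Lipschitz, hence so are the $\mu_j$ and $\delta_j$. We say that a smooth function has \emph{weight $k$} if it is $O(\pi_k)$. Thus $p$ has weight $0$, and (L) says that $P_{m-j}$ has weight $2j$.

\begin{lem}\label{lem:wt}
If $f$ has weight $k$, then $\dif^\alpha f$ has weight $k+|\alpha|$. Moreover, for small $s$ and $k\le m$,
\[
\pi(X,s)\simeq|p(X+is\theta)|\simeq\sup_{|Z|\le s}|p(X+Z)|,\qquad \pi_k(X)\simeq\inf_{0<s\le1}s^{-k}\pi(X,s).
\]
\end{lem}
\begin{proof}
We may assume $0<|\alpha|<m-k$. On a ball with center $X$ and radius $cs$, both $f$ and its Taylor remainder of order $m$ are $O(\prod_{j>k}(\delta_j(X)+s))$. Norms on polynomials of bounded degree are equivalent, so $s^{|\alpha|}\dif^\alpha f(X)$ has the same bound. Let $s\downarrow\delta_{k+|\alpha|}(X)$. The remaining assertions follow from the Lipschitz property and from the same equivalence of norms, applied to $a\mapsto p(X+a\theta)$.
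\end{proof}

We recall two facts on hyperbolic polynomials \cite[Section 12.4]{Ho2}. First, if $q_Y(a\theta+v)=c\prod(a+c_i)$, then
\begin{equation}\label{eq:ci}
\min_i c_i=\min\{\ell(v)\mid H_\ell\in K_q(Y)\}.
\end{equation}
For $q=p$, the $c_i$ are the right derivatives at $Y$, in the direction $v$, of those $\mu_j$ which vanish at $Y$. In particular $K_p(Y)$ is locally uniformly bounded.

Second, let $F$ be a real polynomial with top order part $F^{\rm top}$. Suppose that $F^{\rm top}(\theta)\neq0$ and that $F$ has only real zeros on real lines parallel to $\theta$. Then $F(Y+iv)\ne0$ for real $Y$ and $v\in\Gamma(F^{\rm top})$. By Hurwitz's theorem the localizations of $F$ have no zeros in this tube either, so
\begin{equation}\label{eq:incl}
K_F(Y)\subset K_{F^{\rm top}}(0).
\end{equation}

\begin{lem}\label{lem:limit}
Let $X_k$ converge and $s_k\downarrow0$. Along a subsequence there are $r'\le r$ such that $\delta_j(X_k)/s_k$ tends to $0$ for $j\le r'$, to a positive number for $r'<j\le r$, and to $\infty$ for $j>r$. Moreover
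\[
p(X_k+s_kY)/\pi(X_k,s_k)\to F(Y)=c\,g_1(Y)\cdots g_r(Y)\quad\text{in }C^\infty_{\rm loc},\qquad c\ne0,
\]
where the $g_j$ are the limits of those $\mu_i(X_k+s_k\,\cdot\,)/s_k$ which stay locally bounded. The function $F$ is a polynomial of degree $r$ as in \eqref{eq:incl}, and it vanishes to order $r'$ at $0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:wt} all derivatives of the quotient are locally bounded. Those of order greater than $m$ tend to $0$, since $\pi(X,s)\ge s^m$. Apply the Arzel\`a--Ascoli theorem to the quotient and to the factors. The $g_j$ are Lipschitz, $g_j(Y+a\theta)=g_j(Y)+a$, and exactly $r'$ of them vanish at $0$.
\end{proof}

Note that the homogeneous part of $F$ of degree $i$ is a limit of multiples of the Taylor term of degree $i$ of $p$ at $X_k$. The next lemma is a form of Wakabayashi's semicontinuity theorem \cite{W2}.

\begin{lem}\label{lem:usc}
In Lemma \ref{lem:limit}, let $Y_k\to Y$, $w_k\in K_p(X_k+s_kY_k)$ and $w_k\to w$. Then $w\in K_F(Y)$.
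\end{lem}
\begin{proof}
Changing $X_k$, we may assume $Y_k=0$, so that $r'\ge1$. We use induction on $r'$. If $\delta_{r'}(X_k)=0$ along a subsequence, as is the case for $r'=1$, then multiples of $p_{X_k}$ converge to the localization $F_0$. The assertion then follows from \eqref{eq:ci} and the continuity of roots.

Otherwise apply Lemma \ref{lem:limit} with $s_k'=\delta_{r'}(X_k)$. The limit $F'$ has degree $r'$, its top order part is proportional to $F_0$, and it vanishes to order less than $r'$ at $0$. By induction $w\in K_{F'}(0)$, and $K_{F'}(0)\subset K_F(0)$ by \eqref{eq:incl}.
\end{proof}

\section{Sojourn time near multiple characteristics}\label{sec:soj}

Let $0<\nu\le1/4$ and $0<\ep\le1$. A Lipschitz curve $X(z)$ is a \emph{$(\nu,\ep)$-curve} if for almost every $z$ there are a characteristic $Y$ and $w\in K_p(Y)$ with
\[
|Y-X(z)|\le\nu\big(\delta_2(X(z))+\ep\big),\qquad|\dot X(z)-w|\le\nu.
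\]
Note that $\dot t\ge1/2$ on such a curve. Consider the following condition.

\smallskip\noindent
{\bf(S)} \emph{For each compact $V\subset\R^{1+d}\setminus0$ there are $\nu,C>0$ such that, for all $0<\ep\le1$, every $(\nu,\ep)$-curve in $\{|y|\le\nu\}\times V$ satisfies}
\[
{\rm meas}\,\{z\mid\delta_2(X(z))\le\ep\}\le C\ep.
\]

\begin{prop}\label{pro:S}
If every multiple characteristic over the origin is effective, then {\rm(S)} holds.
\end{prop}
\begin{proof}
Let $E=\{z\mid\delta_2(X(z))\le\ep\}$. We first show that, for small $\nu$,
\begin{equation}\label{eq:scale}
a,b\in E,\ |a-b|>\ep/\nu\quad\Longrightarrow\quad\nu\le\delta_j(X(a))/|a-b|\le1/\nu\ \text{ for some }j.
\end{equation}
Suppose not. Take counterexamples $X_k(\cdot),\ep_k,a_k,b_k$ with $\nu_k\to0$, and put $s_k=|a_k-b_k|\le4\nu_k$. Along a subsequence $X_k(a_k)$ tends to a multiple characteristic $\bar X$ over the origin. Each $\delta_j(X_k(a_k))/s_k$ tends to $0$ or to $\infty$, so $r'=r$ in Lemma \ref{lem:limit}. Thus the limit $F$ is homogeneous, and is a limit localization at $\bar X$.

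The curves $Y_k(z)=(X_k(a_k+s_kz)-X_k(a_k))/s_k$, for $z$ between $0$ and $\pm1$, are uniformly Lipschitz. We may assume that they converge uniformly to $Y(z)$. On them $\nu_k(\delta_2+\ep_k)/s_k\to0$. By Lemma \ref{lem:usc}, the distance from $\dot Y_k(z)$ to the convex set $K_F(Y(z))$ tends to $0$ almost everywhere. Since $\dot Y_k\to\dot Y$ weakly, Mazur's lemma gives $\dot Y\in K_F(Y)$. Since $\delta_2(X_k(b_k))/s_k\to0$, the endpoint $Y(\pm1)$ is a multiple characteristic of $F$. If the sign is negative, replace $Y(z)$ by $-Y(-z)$, noting that $K_F(-Y)=K_F(Y)$. This contradicts Definition \ref{def:eff} and proves \eqref{eq:scale}.

Now let $E_0\subset E$ be finite, with mutual distances greater than $\ep/\nu$. By \eqref{eq:scale}, among the distances from one point of $E_0$ to the others, at most $n_0=n_0(m,\nu)$ can differ pairwise by a factor of at least $2$. Suppose $\#E_0>4^{n_0+1}$. Choose $E_0\supset E_1\supset\dots\supset E_{n_0+1}$ with
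\[
\#E_{i+1}\ge\#E_i/4,\qquad{\rm diam}\,E_{i+1}\le{\rm diam}\,E_i/4,
\]
and take $a\in E_{n_0+1}$. Each $E_i$ with $i\le n_0$ has a point whose distance from $a$ lies between ${\rm diam}\,E_i/2$ and ${\rm diam}\,E_i$. This gives $n_0+1$ such distances, a contradiction. Hence $E$ is covered by $4^{n_0+1}$ intervals of length $2\ep/\nu$.
\end{proof}

\begin{lem}\label{lem:inv}
Conditions \eqref{eq:hyp}, {\rm(S)} and {\rm(L)} are preserved near the origin by the change of variables $\tilde t=t+|x|^2$, $\tilde x=x$, followed by division by the coefficient of $D_{\tilde t}^m$.
\end{lem}
\begin{proof}
Hyperbolicity is preserved because $d\tilde t$ is close to $dt$. By Lemma \ref{lem:wt}, the induced canonical transformation changes $\pi(X,s)$, hence the $\pi_k$ and $\delta_j$, by bounded factors. It preserves the propagation cones. So a $(\nu,\ep)$-curve in the new variables, parametrized by $t$, is a $(C\nu,C\ep)$-curve in the old ones. This gives (S), the bound being trivial when $C\ep>1$. The new term of degree $m-j$ is a sum of smooth multiples of $\dif_\eta^\alpha P_{m-i}$ with $2i+|\alpha|\le2j$ \cite[Theorem 18.1.17]{Ho2}. By Lemma \ref{lem:wt} it has weight $2j$.
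\end{proof}

\section{Construction of the weight $\Phi$}\label{sec:weight}

In Sections \ref{sec:weight}--\ref{sec:proof} we assume (S) and (L). Put
\begin{align*}
W&=\{|y|\le r_0,\ 1/4\le|\xi|\le4,\ |\tau|\le R\},\\
W_1&=\{|y|\le r_0/2,\ 1/3\le|\xi|\le3,\ |\tau|\le R-1\},
\end{align*}
and $W_0=W_1\cap\{1/2\le|\xi|\le2\}$. Here $R$ is so large that $|\lambda_j|\le R-3$ on $W$, and $r_0$ is so small that (S) holds in $W$ with some $\nu$.

Take $0\le b(\xi)\le1$ smooth, with $b=0$ for $1/2\le|\xi|\le2$ and $b=1$ outside $1/3<|\xi|<3$. Fix $\beta_0>0$ so small that $\psi=t+\beta_0b(\xi)$ satisfies $d\psi(w)\ge\nu|d\psi|$ for $w\in K_p(Y)$ and $Y$ near $W$. Then decrease $r_0$ so that $r_0\le\beta_0/4$. Finally fix $\chi\in C_0^\infty({\rm int}\,W)$ equal to $1$ near $W_1$, and let $W'={\rm supp}\,\chi$.

We say that $w$ is \emph{$\ep$-admissible at $X$} if $w\in K_p(Y)$ for some characteristic $Y$ with $|Y-X|\le\nu(\delta_2(X)+\ep)/2$.

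\begin{prop}\label{pro:Lam}
For $0<\ep\le1/2$ there is a real smooth function $\Lambda_\ep$ near $W'$ such that, on $W'$,
\[
|\Lambda_\ep|\le C\log(1/\ep),\qquad|\dif^\alpha\Lambda_\ep|\le C_\alpha\ep^{-|\alpha|}\quad(\alpha\ne0),
\]
and for every $\ep$-admissible $w$
\[
d\Lambda_\ep(w)\ge\nu|d\Lambda_\ep|,\qquad d\Lambda_\ep(w)\ge c/(\delta_2+\ep).
\]
\end{prop}
\begin{proof}
Let $\ep_k=2^k\ep\le1$. Define $S_k(X)$ as the supremum of
\[
\ep_k^{-1}\,{\rm meas}\,\{z\mid\delta_2(X(z))\le\ep_k\}
\]
over all $(\nu,\ep_k)$-curves in $W$ ending at $X$, including the trivial one. By (S), $0\le S_k\le C$.

Let $w$ be $\ep$-admissible at $X\in W'$, and let $|w'-w|\le\nu$. If $c_0$ is small, every segment with velocity $w'$ in the ball $B(X,2c_0\ep_k)$ is a $(\nu,\ep_k)$-curve in $W$. By concatenation, $S_k$ is nondecreasing along these segments. If $\delta_2(X)\le\ep_k/2$, it increases along them at a rate at least $1/\ep_k$. The upper semicontinuous envelope of $S_k$ has the same properties.

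Let $\tilde S_k$ be the convolution of this envelope with a standard mollifier of radius $c_0\ep_k$. Then $|\dif^\alpha\tilde S_k|\le C_\alpha\ep_k^{-|\alpha|}$. Also $d\tilde S_k(w')\ge0$ at $X$ for all such $w'$, so $d\tilde S_k(w)\ge\nu|d\tilde S_k|$. Moreover $d\tilde S_k(w)\ge1/\ep_k$ if $\delta_2(X)\le\ep_k/2$.

Put $\Lambda_\ep=t+\sum_k\tilde S_k$. For the last inequality use the least $k$ with $\ep_k\ge2\delta_2(X)$ if $\delta_2(X)\le1/4$, and use the term $t$ otherwise.
\end{proof}

Let $L,N,M\ge1$ be parameters, to be chosen in this order, and let $h>0$ be small depending on them. Define
\[
\omega=(Nh)^{1/2},\qquad\ep=L\omega,\qquad\Phi=\omega\ep\Lambda_\ep+Mh\log(1/h)\,\psi.
\]
On $W'$ we have, with constants \emph{independent of $L,N,M,h$},
\begin{gather}
|\dif^\alpha\Phi|\le C_\alpha\omega^{2-|\alpha|}\quad(\alpha\ne0),\label{eq:Phi1}\\
d\Phi(w)\ge\nu|d\Phi|,\qquad d\Phi(w)\ge\frac{c\,\omega^2}{\delta_2+\omega}\qquad(w\text{ $\ep$-admissible}).\label{eq:Phi2}
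\end{gather}
Moreover $|\omega\ep\Lambda_\ep|\le C_3h\log(1/h)$, where $C_3$ depends on $L,N$ but not on $M$. Hence $\mathsf w=h^{-2C_3-M\beta_0/2}e^{-2\Phi/h}$ satisfies
\begin{equation}\label{eq:w}
\mathsf w\ge1\ \text{ on }W_0,\qquad\mathsf w\le h^{M\beta_0-4C_3}\ \text{ where }b=1,\qquad\mathsf w\le h^{-M\beta_0-4C_3}\ \text{ on }W'.
\end{equation}

\section{Localized symbols and multiplier}\label{sec:mult}

\subsection{Localization by absorption}

We extend $P$ to $\R^n$, $n=1+d$, making it dissipative away from the origin. Let $\kappa$ be a smooth map of $\R^n$ into $\{|y|\le2r_0\}$ which is the identity for $|y|\le r_0$ and constant for large $|y|$. Let $0\le a(y)\le1$ be smooth, with $a=0$ for $|y|\le r_0/4$ and $a=1$ for $|y|\ge r_0/3$.

Multiply the convolution kernel of $\langle D_x\rangle$ by an even cutoff equal to $1$ near $0$ and supported in $|x|\le r_0/8m$. Denote the resulting real symbol by $[\xi]$. Then $[\xi]-\langle\xi\rangle$ is rapidly decreasing. For $0\le\varsigma\le1$ let $\tilde P$ be the operator with left symbol
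\[
P\big(\kappa(y),\ \tau-i(a(y)+\varsigma)[\xi],\ \xi\big),
\]
and let $\tilde P_\gamma=e^{-\gamma t}\tilde Pe^{\gamma t}$. If $\varsigma=0$, then $\tilde Pu=Pu$ in $|y|\le r_0/4$. This equality holds everywhere if $u$ is supported in $|y|\le r_0/8$.

Let $1\le\gamma\le C_*/h$, where the constant $C_*$ is fixed in Proposition \ref{pro:global}. All estimates below are uniform in $\gamma$ and $\varsigma$. On $W$ the semiclassical symbol of $h^m\tilde P_\gamma$ is $\sum h^jP^\sigma_{m-j}$, where
\[
f^\sigma(X)=f(X-i\sigma(X)\theta),\qquad\sigma=(a+\varsigma)\,h[\xi/h]+h\gamma.
\]
Near $W$ the function $\sigma$ is nonnegative with bounded derivatives, so $|d\sigma|\le C\sigma^{1/2}$. Put
\[
\rho=\delta_2+\sigma+\omega,\qquad\Pi=\prod_{j=2}^m(\delta_j+\sigma+\omega).
\]
Then $\pi_k\le C\Pi\rho^{1-k}$ for every $k\ge0$. Expand $P^\sigma_{m-j}$ in powers of $\sigma$ and use (L), Lemma \ref{lem:wt} and $\sigma\le\rho$. This gives
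\begin{equation}\label{eq:symb}
|\dif^\alpha P^\sigma_{m-j}|+|(\dif^\alpha P_{m-j})^\sigma|\le C_\alpha\Pi\,\rho^{1-2j-|\alpha|}.
\end{equation}

\subsection{A pointwise inequality}

Put $v=-H_\Phi$ and $s=|v|=|d\Phi|$. Then $s\le C\omega$, and $\ell(v)=d\Phi(H_\ell)$ for linear $\ell$. Define
\[
Z=\nabla\Phi-iv,\qquad\hat p=\sum_{|\alpha|\le m}\frac{Z^\alpha}{\alpha!}\,\dif^\alpha(p^\sigma).
\]
Terms in which $\sigma$ is differentiated are $O(s(s+\sigma^{1/2})\Pi)$. Since $s\sigma^{1/2}\le s^{1/2}(s+\sigma)$,
\begin{equation}\label{eq:freeze}
\hat p=\sum_{|\alpha|\le m}\frac{Z^\alpha}{\alpha!}(\dif^\alpha p)^\sigma+O\big(\omega^{1/2}(s+\sigma)\Pi\big).
\end{equation}
Mollifying $\rho$ at a scale comparable to $\omega$, we get $\tilde\rho\simeq\rho$ with $|\dif^\alpha\tilde\rho|\le C_\alpha\omega^{1-|\alpha|}$ for $\alpha\ne0$. Our multiplier is
\[
G=i\,\dif_\tau p+C_0\,\overline{\hat p}/\tilde\rho.
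\]
By \eqref{eq:Phi1} and \eqref{eq:symb}, $|\hat p|\le C\rho\Pi$ and $|\dif^\alpha\hat p|\le C_\alpha\Pi\omega^{1-|\alpha|}$ for $\alpha\ne0$. Hence
\begin{equation}\label{eq:G}
|G|\le C\Pi,\qquad|\dif^\alpha G|\le C_\alpha\Pi\rho^{-1}\omega^{1-|\alpha|}\quad(\alpha\ne0).
\end{equation}

\begin{prop}\label{pro:point}
There are $L$, $C_0$ and $c>0$, independent of $N$ and $M$, such that for small $h$
\[
\re(G\hat p)\ge c\,\omega^2\Pi^2/\rho\qquad\text{on }W'.
\]
\end{prop}
\begin{proof}
We distinguish two cases by means of a large constant $C_1$, which will not depend on $L$.

\emph{Case 1: $\delta_1+s+\sigma<\rho/C_1$.} Let $Y\in X+\R\theta$ be a characteristic with $|Y-X|=\delta_1$. For large $C_1$ we have $\delta_1\le\nu(\delta_2+\ep)/2$, so \eqref{eq:Phi2} applies to $K_p(Y)$. It gives $s\ge c\,\omega^2/\rho$. Since $s<\rho/C_1$, it follows that $\omega\le\rho/4$ and $\delta_2\ge\rho/4$ for large $C_1$.

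Thus $Y$ is simple and $|\dif_\tau p(Y)|\ge c\Pi$. We have $dp(Y)=\dif_\tau p(Y)\,\ell$ with $H_\ell\in K_p(Y)$, so $\ell(v)\ge\nu s$. Also $dp(X)-dp(Y)=O(\Pi/C_1)$. By \eqref{eq:symb} and \eqref{eq:freeze},
\[
-\im\hat p=dp(X)(v+\sigma\theta)+O\big((s+\sigma)\Pi\,(C_1^{-1}+\omega^{1/2})\big).
\]
Therefore
\[
\re(G\hat p)\ge-\dif_\tau p\cdot\im\hat p\ge(s+\sigma)\Pi^2\big(c-CC_1^{-1}-C\omega^{1/2}\big).
\]
Fix $C_1$ large. The assertion then follows from $s\ge c\,\omega^2/\rho$.

\emph{Case 2: $\delta_1+s+\sigma\ge\rho/C_1$.} We claim that for some $L$ and $c>0$, and all small $\omega$,
\begin{equation}\label{eq:ell}
|\hat p|\ge c\rho\Pi.
\end{equation}
Granting this, for large $C_0$ we get $\re(G\hat p)\ge C_0|\hat p|^2/\tilde\rho-C\Pi|\hat p|\ge c\rho\Pi^2$. This suffices, since $\rho\ge\omega$.

If \eqref{eq:ell} fails, there are $L_k\to\infty$, $\omega_k\to0$, weights satisfying \eqref{eq:Phi1} and \eqref{eq:Phi2}, and points $X_k$ in Case 2 at which $\hat p/\rho\Pi\to0$.

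Suppose first that $s/\rho\to0$ along a subsequence. Then $\delta_1+\sigma\ge\rho/2C_1$, so $|p^\sigma|\simeq\prod(\delta_j+\sigma)\ge c\rho\Pi$. But $\hat p-p^\sigma=O(s\Pi)$, a contradiction.

Hence $s\simeq\rho\simeq\omega_k$ and $\rho\Pi\simeq\pi(X_k,\omega_k)$. Apply Lemma \ref{lem:limit} with $s_k=\omega_k$, obtaining $F=c\,g_1\cdots g_r$. We may assume that $Z/\omega_k\to u_*-iv_*$ with $u_*,v_*$ real and $v_*\neq0$, and that $\sigma/\omega_k\to\sigma_*\ge0$. By \eqref{eq:freeze},
\[
F(u_*-iv')=0,\qquad v'=v_*+\sigma_*\theta.
\]
Since $L_k\to\infty$, for any fixed $C$ and large $k$ all vectors of $K_p(Y)$ with $|Y-X_k|\le C\omega_k$ are admissible at $X_k$. Apply \eqref{eq:ci} and \eqref{eq:Phi2} at the characteristics $Y=X'-\mu_j(X')\theta$, where $X'=X_k+O(\omega_k)$. We find that each $\mu_j$ with $\mu_j(X_k)=O(\omega_k)$ has right derivative at least $\nu s$ at $X'$ in the direction $v(X_k)$.

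In the limit, $z\mapsto g_j(u_*+zv')$ is Lipschitz and increases at a rate at least $\nu|v_*|$. So it has one real zero $z_j$, and its modulus is comparable to $|z-z_j|$. The polynomial $F(u_*+zv')$ is therefore a nonzero multiple of $\prod_{j\le r}(z-z_j)$. It cannot vanish at $z=-i$, which is again a contradiction.
\end{proof}

\section{Weighted estimates}\label{sec:est}

\subsection{Integration by parts}

For $X=(y,\eta)$ let
\[
\phi_X(y')=(\pi h)^{-n/4}e^{i\eta\cdot(y'-y)/h-|y'-y|^2/2h},\qquad Tu(X)=(2\pi h)^{-n/2}(u,\phi_X).
\]
The FBI transform $T$ is an isometry from $L^2(\R^n)$ into $L^2(\R^{2n})$. We use its microlocality and the usual semiclassical elliptic estimates \cite{Ma}. Put $\cD=\dif_y-i\dif_\eta$ and $\bar\cD=\dif_y+i\dif_\eta$. The following is a form of the standard Toeplitz identity.

\begin{lem}\label{lem:fbi}
There are homogeneous constant coefficient operators ${\mathcal L}_{\beta k}$ of order $|\beta|+2k$, with ${\mathcal L}_{\beta0}=\cD^\beta/\beta!$, such that the following holds. If $A(X)$ is bounded with all its derivatives, then for every $J$, uniformly in $X$,
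\[
T\big(A(y,hD)u\big)\,\overline{Tu'}=\sum_{|\beta|+2k<J}h^k({\mathcal L}_{\beta k}A)\Big(\frac h2\bar\cD\Big)^\beta\big(Tu\,\overline{Tu'}\big)+O(h^{J/2-n})\|u\|\|u'\|.
\]
\end{lem}
\begin{proof}
Write $z=y'-y$ and expand $A$ at $X$ to order $J$. The adjoint of the remainder maps $\phi_X$ to a function of norm $O(h^{J/2})$, as one sees by the rescaling $z=h^{1/2}z'$.

We have $(hD-\eta)(g\phi_X)=(hD_zg+izg)\phi_X$. So the Taylor monomial $z^\alpha(hD-\eta)^{\alpha'}$ contributes $T(g(z)u)$, where $g$ is $z^\alpha(-iz)^{\alpha'}$ plus terms $h^kz^\beta$ with $k\ge1$ and $|\beta|+2k=|\alpha+\alpha'|$. The leading terms add up to $\sum z^\beta\cD^\beta A/\beta!$.

On the other hand, differentiating $\phi_X$ gives, for any polynomial $g$,
\[
\frac h2\bar\cD_j\big(T(gu)\,\overline{Tu'}\big)=T\Big(\big(z_jg-\tfrac h2\dif_jg\big)u\Big)\,\overline{Tu'}.
\]
Hence $(\frac h2\bar\cD)^\beta(Tu\,\overline{Tu'})=T(g_\beta u)\overline{Tu'}$, where $g_\beta$ is $z^\beta$ plus terms $h^kz^{\beta'}$ with $k\ge1$ and $|\beta'|+2k=|\beta|$. Expressing the monomials through the $g_\beta$ proves the lemma.
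\end{proof}

\subsection{Estimate at one frequency}

Let $\|u\|_s=\|(\gamma^2+|D_y|^2)^{s/2}u\|$ and $u\in H^\infty(\R^n)$.

\begin{prop}\label{pro:h}
Let $\chi_0(\eta)\in C_0^\infty(\{1/2<|\xi|<2\})$. For every $J_0$ there are $J_1$, $C$, $h_0$ such that
\[
\|\chi_0(hD)u\|\le Ch^{J_0}\big(\|\tilde P_\gamma u\|_{J_1}+\|u\|\big),\qquad h\le h_0,\quad1\le\gamma\le C_*/h.
\]
\end{prop}
\begin{proof}
Let $\chi_1(\eta)\in C_0^\infty(\{\xi\ne0\})$ equal $1$ near ${\rm supp}\,\chi_0$ and near the projection of $W$. Let $A$ be the semiclassical symbol of $h^m\tilde P_\gamma\chi_1(hD)$, and put ${\mathcal N}=\|\tilde P_\gamma u\|_{J_1}+\|u\|$. For any $J_1$, the function $A(y,hD)u$ is $O(h^{J_1}{\mathcal N})$ microlocally where $\chi_1=1$.

There $A$ is elliptic if $|y|\ge r_0/3$, or if $|\tau|\ge R-2$ and $|\xi|\le 4$. So $u$ is $O(h^{J_1}{\mathcal N})$ microlocally in the interior of these regions. It is therefore enough to bound $\|Tu\|_{L^2(W_0)}$.

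Apply Lemma \ref{lem:fbi} to each component, with $J=2(J_1+n)$, and integrate by parts. By \eqref{eq:w},
\begin{equation}\label{eq:id}
\int\langle{\mathcal B}\,Tu,Tu\rangle\,dX=O\big(h^{J_1-M\beta_0-4C_3}{\mathcal N}^2\big),
\end{equation}
where
\[
{\mathcal B}=\mathsf w\sum_{j}\sum_{|\beta|+2k<J}h^{j+k}\Big(\bar\cD\Phi-\frac h2\bar\cD\Big)^\beta\big(\chi G\,{\mathcal L}_{\beta k}P^\sigma_{m-j}\big).
\]
We have $|{\mathcal B}|\le C\mathsf w$ on $W'$.

We now estimate ${\mathcal B}/\mathsf w$ on $W_1$, where $\chi=1$. Expand the powers. Let $i$ be the number of factors $h\bar\cD$ in a term, and put $l=|\beta|+2k+2j$. Since $\bar\cD\Phi\cdot\cD=Z\cdot\dif_X$, the terms with $i=j=k=0$ and $l\le m$ add up to $G\hat p$. The other terms are of three kinds.

\emph{Terms with $l=1$.} These add up to $-\frac h2\bar\cD\cdot(G\,\cD p^\sigma)$, which is $O(h\Pi^2/\rho)$ by \eqref{eq:symb} and \eqref{eq:G}.

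\emph{Terms with $2\le l\le m$.} Here $i+j+k\ge1$. By \eqref{eq:Phi1}, \eqref{eq:symb} and \eqref{eq:G}, each factor $\bar\cD\Phi$ contributes $O(\omega)$. Each factor $h\bar\cD$ contributes $O(h/\omega)=O(\omega/N)$, wherever it falls. So such a term is bounded by
\[
CN^{-(i+j+k)}\omega^l\rho^{1-l}\Pi^2\le Ch\Pi^2/\rho.
\]
In these first two kinds the constants do not depend on $N$, $M$, $J$.

\emph{Terms with $l>m$.} These are bounded by $C_J\Pi\omega^{m+1}$. Since $\Pi/\rho\ge\omega^{m-2}$, this is at most $C_JN\omega\cdot h\Pi^2/\rho$, which is $o(h\Pi^2/\rho)$ as $h\to0$.

Thus, for small $h$,
\[
|{\mathcal B}-\mathsf wG\hat p|\le C_2\,\mathsf w\,h\Pi^2/\rho\qquad\text{on }W_1,
\]
with $C_2$ independent of $N$, $M$, $J$. Recall that $\omega^2=Nh$, and fix $N$ so that $cN\ge C_2+1$, with $c$ from Proposition \ref{pro:point}. Then the Hermitian part of ${\mathcal B}$ is at least $\mathsf wh\Pi^2/\rho\ge\mathsf wh^m$ on $W_1$.

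Each point of $W'\setminus W_1$ has $b=1$, or $|y|>r_0/2$, or $|\tau|>R-1$. In the first case we use \eqref{eq:w}, and in the other two the elliptic estimate. Now \eqref{eq:id} gives
\[
h^m\|Tu\|^2_{L^2(W_0)}\le C\big(h^{M\beta_0-4C_3}+h^{J_1-M\beta_0-4C_3}\big){\mathcal N}^2.
\]
Since $C_3$ does not depend on $M$, it remains to choose first $M$ and then $J_1$ large.
\end{proof}

\subsection{Conclusion}

\begin{prop}\label{pro:global}
For every integer $s\ge1$ there are $s'$, $\gamma_s$, $C$ such that
\[
\|u\|_s\le C\|\tilde P_\gamma u\|_{s'},\qquad u\in H^\infty(\R^n),\quad\gamma\ge\gamma_s,\quad0\le\varsigma\le1.
\]
\end{prop}
\begin{proof}
Suppose that $c_*$ is small, $\gamma$ is large, and $u$ has spectrum in $|\xi|\le2c_*|\tau-i\gamma|$. Then $(D_t-i\gamma)^m$ dominates the other terms of $\tilde P_\gamma$, so $\|u\|_m\le C\|\tilde P_\gamma u\|$.

Let $\Theta(\eta,\gamma)$ be homogeneous of degree $0$, supported in this cone, and equal to $1$ for $|\xi|\le c_*|\tau-i\gamma|$. Commuting $\Theta\,(\gamma^2+|D_y|^2)^{(s-m)/2}$ with the coefficients of $\tilde P_\gamma$, we get
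\[
\|\Theta u\|_s\le C\big(\|\tilde P_\gamma u\|_{s-m}+\|u\|_{s-1}\big).
\]
The support of $1-\Theta$ is covered by the dyadic regions $1/2<h|\xi|<2$ with $h=2^{-k}$. On them $h|\tau|$ and $h\gamma$ are at most $C_*=2/c_*$. In particular $h$ is small when $\gamma$ is large. Sum Proposition \ref{pro:h} over these $h$, with $J_0=s+1$. Altogether
\[
\|u\|_s\le C\big(\|\tilde P_\gamma u\|_{s'}+\|u\|_{s-1}\big).
\]
The last term is absorbed, since $\|u\|_{s-1}\le\gamma^{-1}\|u\|_s$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:sys}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{pro:S}, condition (S) holds. Let $U=\{t>-\delta,\ t+|x|^2<\delta\}$ with $\delta$ small, and let $|t_0|<\delta$.

\emph{Existence.} Let $f\in C_0^\infty(U)$ vanish for $t<t_0$. For $\varsigma>0$, the equation $\tilde Pu=f$ reduces to a first order system in $t$ whose principal symbol has eigenvalues with imaginary part at least $\varsigma|\xi|$. Such a system is parabolic \cite[Chapter III]{Tr}. So there is a solution $u_\varsigma\in C^\infty(\R;H^\infty(\R^d))$ vanishing for $t<t_0$.

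For large $t$ the coefficients are constant, $f=0$, and the roots of the full symbol satisfy $\im\tau\ge-C$, uniformly in $\varsigma$. Hence $e^{-\gamma t}u_\varsigma\in H^\infty(\R^n)$ for $\gamma>C$. By Proposition \ref{pro:global}, for each $s$ and large $\gamma$ the functions $e^{-\gamma t}u_\varsigma$ are bounded in $H^s$ as $\varsigma\to0$. A weak limit $u$ is smooth, vanishes for $t<t_0$, and solves $\tilde Pu=f$ with $\varsigma=0$. Thus $Pu=f$ in $U$.

\emph{Uniqueness.} Let $u\in C^\infty(U)$ vanish for $t<t_0$, with $Pu=0$. Put $\tilde t=t+|x|^2$ and let $t_1<\delta$. Multiply $u$ by a cutoff function of $\tilde t$ which is $1$ for $\tilde t\le t_1$ and $0$ near $\tilde t=\delta$. We obtain $u_1\in C_0^\infty(U)$ with $Pu_1=0$ for $\tilde t\le t_1$. By Lemma \ref{lem:inv}, Proposition \ref{pro:global} applies in the variables $(\tilde t,x)$. It gives
\[
\|e^{-\gamma\tilde t}u_1\|\le C\gamma^{s'}e^{-\gamma t_1}.
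\]
Letting $\gamma\to\infty$, we get $u=0$ for $\tilde t<t_1$. Hence $u=0$ in $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sys}]
Let ${\mathcal P}=D_t-A+B$ and $p=\det(\tau-A)$, and let ${\mathcal M}$ be the adjugate matrix of $\tau-A$. We may assume that the size $m$ is at least $2$. Uniform diagonalizability gives $|(\tau-A)^{-1}|\le C/\delta_1$, so ${\mathcal M}$ has weight $1$.

Both ${\mathcal P}{\mathcal M}(y,D)$ and ${\mathcal M}(y,D){\mathcal P}$ have principal symbol $p$. Their terms of degree $m-j$ involve at most $j$ derivatives of ${\mathcal M}$. By Lemma \ref{lem:wt} these terms have weight $j+1\le2j$ for $j\ge1$. So Theorem \ref{thm:main} applies to both operators, with a common $U$. The first gives existence for ${\mathcal P}$ and the second gives uniqueness.
\end{proof}

\section{Proof of Theorem \ref{thm:iff}}\label{sec:nec}

\subsection{A necessary condition}

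The next result does not use effectiveness.

\begin{prop}\label{pro:nec}
Let $P$ be scalar and let \eqref{eq:CP} be $C^\infty$ well-posed. Then there is $r_1>0$ such that for every $c>0$
\[
|P_{m-j}(X)|\le C_c\,s^{-(2+c)j}\,\pi(X,s),\qquad|y|\le r_1,\quad|\eta|=1,\quad0<s\le1.
\]
\end{prop}
\begin{proof}
Let ${\mathcal G}$ be the solution operator of \eqref{eq:CP}, and let $\Omega=\{|y|\le3r_1\}$ with $r_1$ small. As in \cite{IP,Ho1}, the closed graph theorem and uniqueness give a $k_0$ such that
\begin{equation}\label{eq:apriori}
|{\mathcal G}f(t,x)|\le C\sum_{|\alpha|\le k_0}\sup_{t'\le t,\,x'}|\dif^\alpha f(t',x')|,\qquad(t,x)\in\Omega,\quad f\in C_0^\infty(\Omega).
\end{equation}
Suppose that
\[
E(X,s)=\max_{j\ge1}\big(s^{(2+c)j}|P_{m-j}(X)|/\pi(X,s)\big)^{1/j}
\]
is unbounded for $|y|\le r_1$, $|\eta|=1$. We find a nonreal zero of a rescaled full symbol, and show that it contradicts \eqref{eq:apriori}.

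Let $(X_k,s_k)$, with $X_k=(y_k,\eta_k)$, maximize $(2r_1-|y|)^{2m}E$ over $|y|\le2r_1$, $|\eta|=1$, $1/k\le s\le1$. The maxima tend to $\infty$, while $E\le Cs^{-m}$. Hence $s_k=o(2r_1-|y_k|)$. By maximality and homogeneity, for each $R'\ge1$ and large $k$,
\[
E(X_k+s_kY,R's_k)\le2E(X_k,s_k),\qquad|Y|\le R'.
\]
Put $h=s_k^{2+c}/E(X_k,s_k)$ and
\[
f_j(Y)=h^jP_{m-j}(X_k+s_kY)/\pi(X_k,s_k).
\]
Along a subsequence $f_0$ tends to a polynomial $F_0$ of some degree $r$, as in Lemma \ref{lem:limit}. The preceding inequality gives $\limsup|f_j(Y)|\le C(1+|Y|)^{r-(2+c)j}$. The derivatives of $f_j$ of order greater than $m$ tend to $0$. So we may assume that $f_j\to F_j$ in $C^\infty_{\rm loc}$, where $F_j$ is a polynomial with $\deg F_j<r-2j$ for $j\ge1$. By the choice of $h$, $\max_{j\ge1}|F_j(0)|=1$.

For $z>0$ consider $Q(\zeta)=\sum_jz^jF_j(\zeta\theta)$. The terms with $j\ge1$ have degree at most $r-3$. So the sum of the roots of $Q$ and the sum of their squares are real and independent of $z$. Their product is unbounded as $z\to\infty$. Hence for some $z$ the roots are not all real, and since their sum is real, one root $\zeta_0$ has $\im\zeta_0<0$.

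Replace $h$ by $zh$, and put $Q_k=\sum_jf_j$, so that $Q_k(\zeta\theta)\to Q(\zeta)$. Since $h\le Cs_k^{2+c}$, the number $\hbar=h^{1/2}/s_k$ is bounded by a positive power of $h$. Let ${\mathcal C}$ be a small circle about $\zeta_0$ in $\im\zeta<0$ on which $Q\ne0$. Put
\[
e_\zeta=\exp\big(i(\eta_k+s_k\zeta\theta)\cdot(y-y_k)/h\big),\qquad y'=(y-y_k)/h^{1/2},
\]
where $\theta$ is regarded as a covector. Then $|e_\zeta|\le1$ in the past of $y_k$ for $\zeta\in{\mathcal C}$. For $\varphi(y')\in C_0^\infty$,
\[
h^mP(e_\zeta\varphi)=\pi(X_k,s_k)\,e_\zeta\,Q_k(\hbar y',\zeta\theta+\hbar D_{y'})\varphi.
\]
The last operator is $Q_k(\zeta\theta)+\hbar{\mathcal R}$, where ${\mathcal R}$ is a differential operator whose coefficients are bounded in $C^\infty_{\rm loc}$.

Fix $\varphi$ with $\varphi(0)=1$. For $\zeta\in{\mathcal C}$ let $\varphi_\zeta=\sum_{i<J}(-\hbar{\mathcal R})^i\varphi/Q_k(\zeta\theta)^{i+1}$. Then
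\[
h^mP(e_\zeta\varphi_\zeta)=\pi(X_k,s_k)\,e_\zeta\big(\varphi+O(\hbar^J)\big).
\]
Apply ${\mathcal G}$, evaluate at $y_k$, and use \eqref{eq:apriori}. For large $J$, the entire function
\[
g_k(\zeta)=h^{-m}\pi(X_k,s_k)\,{\mathcal G}(e_\zeta\varphi)(y_k)
\]
satisfies on ${\mathcal C}$
\[
g_k(\zeta)=\varphi_\zeta(0)+O(h^{-m-k_0}\hbar^J)=1/Q(\zeta)+o(1).
\]
Thus $g_kQ\to1$ uniformly on ${\mathcal C}$, although $g_kQ$ vanishes at $\zeta_0$. This contradicts the maximum principle.
\end{proof}

\subsection{End of the proof}

(i) Sufficiency is Theorem \ref{thm:main}. For necessity, consider
\[
s\mapsto\min_{|y|\le r_1,\ |\eta|=1}\frac{|p(X+is\theta)|^2}{|p(X+is\theta)|^2+s^{4j}|P_{m-j}(X)|^2}.
\]
This function is positive, bounded and subanalytic. So it is asymptotic to $c's^{a}$ as $s\to0$, with $c'>0$ and $a\ge0$ \cite{BM}. Proposition \ref{pro:nec} forces $a=0$. Hence $|P_{m-j}|\le Cs^{-2j}\pi(X,s)$, which is (L) by Lemma \ref{lem:wt}.

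(ii) Suppose that \eqref{eq:CP} is well-posed, and let $Y\in\Sigma_r$. Proposition \ref{pro:nec} with $s=|X-Y|$ gives $P_{m-j}(X)=O(|X-Y|^{r-(2+c)j})$. Taking $cj<1$ we obtain (IP).

Conversely, assume (IP) and (R). Fix $X$ and $j\ge1$, and put $d_r=\min\{c_0,{\rm dist}(X,\Sigma_r)\}$ with $c_0$ small. For $2j<r\le m$, let $M_r$ be the maximum of the derivatives of $P_{m-j}$ of order $r-2j-1$ on the closed ball of radius $d_r$ about $X$. Let $M_{m+1}$ be a bound for those of order $m-2j$.

If $d_r<c_0$, this ball contains a point of $\Sigma_r$, where those derivatives vanish. Since $d_r$ is nondecreasing in $r$, we get $M_r\le Cd_rM_{r+1}$. If $d_r=c_0$, then trivially $M_r\le Cd_r\cdots d_m$. Hence $|P_{m-j}(X)|\le Cd_{2j+1}\cdots d_m$. By (R) this gives (L), and Theorem \ref{thm:main} applies.\qed

\section{Examples of effective characteristics}\label{sec:ex}

\begin{prop}\label{pro:ex}
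Let $\bar X$ be a characteristic of multiplicity $r\ge2$.
\begin{enumerate}
\item[\rm(i)] If $r=2$, then $\bar X$ is effective if and only if the Hamilton map of $p$ at $\bar X$ has nonzero real eigenvalues.
\item[\rm(ii)] Let $r\ge3$ and let $\Sigma_r$ be a manifold near $\bar X$. Suppose that, outside $T_{\bar X}\Sigma_r$, every multiple characteristic of $p_{\bar X}$ is double and effectively hyperbolic. Then {\rm(R)} holds near $\bar X$. Moreover $\bar X$ is effective if and only if no generalized bicharacteristic of $p_{\bar X}$ leads from $0$ to a multiple characteristic of $p_{\bar X}$. This holds in particular if $K_p(\bar X)$ contains no such characteristic.
\item[\rm(iii)] Suppose that near $\bar X$ the symbol $p$ is a product of smooth factors $q_j=\tau-\tilde\lambda_j(y,\xi)$. Then $\bar X$ is effective if and only if the factors vanishing at $\bar X$ can be numbered so that $\{q_i,q_j\}(\bar X)>0$ for $i<j$.
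\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:limit}, limit localizations have degree at most $r$, and those of degree $r$ are multiples of $p_{\bar X}$. By \eqref{eq:incl} and convexity, a generalized bicharacteristic of $q$ with $Y(0)=0$ has $Y(1)\in K_q(0)$.

(i) The multiple characteristics of $p_{\bar X}$ form the kernel of the Hamilton map. If $w\in K_p(\bar X)$ lies in this kernel, then $zw$ is a generalized bicharacteristic. So $\bar X$ is effective if and only if $K_p(\bar X)$ misses the kernel. This is equivalent to the existence of nonzero real eigenvalues \cite[Corollary 1.4.7]{Ho1}.

(ii) Let $X_k\to\bar X$ with $X_k\notin\Sigma_r$. Let $Z_k$ be a nearest point of $\Sigma_r$, and $d_k=|X_k-Z_k|$. Then $d_k^{-r}p(Z_k+d_k\,\cdot\,)\to p_{\bar X}$. Along a subsequence, $(X_k-Z_k)/d_k$ tends to a unit normal $Y$ of $\Sigma_r$. Since $p_{\bar X}$ vanishes at $Y$ to order at most $2$, we have $\delta_3(X_k)\simeq\delta_r(X_k)\simeq d_k$. This proves (R). It also shows that limit localizations have degree $r$ or at most $2$. Those of degree $2$ are multiples of localizations of $p_{\bar X}$ at double characteristics $Y$. The argument of (i) applies to them.

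(iii) Put $\ell_j=dq_j(\bar X)$. The limit localizations are multiples of products of some of the $\ell_j$. For such a product, $K(Y)$ is the convex hull of the $H_{\ell_j}$ with $\ell_j(Y)=0$.

If the numbering is impossible, then either a bracket vanishes or three brackets $\{\ell_i,\ell_j\}$, $\{\ell_j,\ell_k\}$, $\{\ell_k,\ell_i\}$ have the same sign. These two or three forms then vanish at a convex combination $w$ of their Hamilton vectors. The curve $zw$ shows that $\bar X$ is not effective.

If the numbering exists, let $\ell_k$ be the last factor of the product, and let $Y(z)$ start at $0$. Then $\ell_k(\dot Y)\ge0$, with equality only where $\dot Y=H_{\ell_k}$. Suppose that $\ell_k(Y)=0$ on a maximal interval $[0,z_0]$ with $z_0>0$. Then $Y=zH_{\ell_k}$ there, and no other factor vanishes at $Y(z_0)$. So $z_0=1$, and $Y(1)$ is simple. Otherwise $\ell_k(Y)>0$ for $z>0$. We then discard $\ell_k$ and argue by induction.
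\end{proof}

In (ii) nothing is assumed about the set of double characteristics of $p$ accumulating at $\bar X$. If $p_{\bar X}$ is strictly hyperbolic across $\Sigma_r$, the condition reduces to transversality of the propagation cone. In (iii) the sign condition on triples goes back to Iwasaki \cite{Iw2,N3}; here the crossings need not be normal.

Finally, let $d=2$ and $p=q_1q_2q_3q_4$, where
\[
q_1=\tau,\quad q_2=\tau-\xi_1+t\xi_2,\quad q_3=\tau-3\xi_1+(t-x_1)\xi_2,\quad q_4=\tau-2\xi_1+(t-x_1)\xi_2.
\]
Then $\{q_i,q_j\}=\xi_2$ for $i<j$, so the quadruple characteristics over the origin are effective. The vector $H_{q_1}+H_{q_4}$ lies in the propagation cone and is tangent to the double manifold $q_2=q_3=0$. Hence no function vanishing on that manifold increases strictly along the whole cone. This is why $\Phi$ has to follow the individual sheets of $p=0$.

\end{document}
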